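# Multidimensional Sampling at the Landau Rate: Logarithmic and Polynomial Lebesgue Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper asks which polyhedral spectral supports can be sampled at the Landau rate without large amplification of bounded sample errors. The amplification is measured by the Lebesgue constant. For a convex polytope of size $n$ in dimension $d$, the classical lower bound is of order $\log^d n$.

For a triangle, it is shown that every sampling set at the Landau rate has Lebesgue constant at least $cn^{1/10}$. Thus trigonometric interpolation of total degree $n$ in two variables is polynomially worse than Fourier projection, wherever the nodes are placed. For simplices, the exponent obtained tends to $1/2$ with the dimension.

A power law is then proved for every polytope, convex or not, for which the facet areas in some two opposite directions differ. It persists under slight oversampling, under nonlinear reconstruction, and for continuous-space images. For lattice polygons the result is a complete dichotomy. Either a union of lattice cosets attains the Landau rate with Lebesgue constant $O(\log^2 n)$, or every sampling set at that rate has polynomial growth.

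## I. Introduction

A periodic image with $N$ frequencies can be recovered from $N$ well chosen samples, and from no fewer. This is the finite form of Landau's bound [2]. Prelee and Neuhoff [1] showed that Manhattan grids attain the bound for cross-shaped spectral supports, and that reconstruction needs only a few ideal filters. Consequently, for fixed grid parameters, bounded sample errors such as quantization errors are amplified by at most a power of the logarithm of the image size. The worst-case amplification is the *Lebesgue constant* of the sampling set.

This paper asks for which shapes of support any sampling set can do as well. An averaging argument bounds the Lebesgue constant below by the $L^1$ norm of the ideal lowpass filter. For the $n$-fold dilate of a convex polytope, that norm has order $\log^d n$ [3], so it does not distinguish one polytope from another.

Call a polytope *balanced* if, for each direction $\nu$, the facets facing $\nu$ and those facing $-\nu$ have the same total area. Manhattan regions are balanced, and triangles are not. The main results are the following.

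(a) For a simplex, every sampling set at the Landau rate has Lebesgue constant at least $c(n/\log^2n)^{\gamma_d}$. Here $\gamma_2=\frac14\log_2\frac43=0.1037\ldots$ and $\gamma_d\to\frac12$. In fact, a single out-of-band tone of unit amplitude aliases to an image whose root-mean-square value is this large (Theorem 2).

(b) For any unbalanced polytope, sampling within a factor $1+\varepsilon$ of the Landau rate amplifies errors by at least $c\varepsilon^{-\gamma}$, for all $\varepsilon\ge 1/n$ (Theorem 3). In particular, this applies to every convex polytope that is not centrally symmetric.

(c) For lattice polygons, the best Lebesgue constant at the Landau rate is $O(\log^2n)$ if the polygon is balanced. Otherwise it lies between two positive powers of $n$ (Theorem 1 and Corollary 1).

The idea is easiest to see for the triangle. Enlarge it by $2m$, and consider the images with the enlarged support that vanish on the samples. Each side contributes a layer of frequencies of thickness $m$, and the coefficients in any two layers determine such an image, up to corner terms. The three layers therefore define three subspaces of dimension $D$ in a space of dimension about $2D$, and these cannot be mutually orthogonal. Since translating a spectrum does not change sampling determinants, this lack of orthogonality becomes a fixed loss between scales $m$ and $2m$. The losses multiply over $\log n$ scales.

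Supports of real-valued images are symmetric, and hence balanced. The lower bounds thus concern complex-valued images, as arise in magnetic resonance imaging with a support constraint.

We next compare these results with previous work. Sampling on unions of lattice cosets goes back to Cheung and Marks [4]. The construction in Section III is the multi-tiling method of Grepstad and Lev [5] and Kolountzakis [6], with the Lebesgue constant estimated. It is included to complete the dichotomy; the contribution of this paper lies in the lower bounds.

In one dimension, the optimal sampling constant grows logarithmically as the Landau rate is approached [7]. In several dimensions, the growth of optimal Lebesgue constants is a standing question of interpolation theory [8]. The Padua points [9] achieve $O(\log^2n)$ for total degree on the real square, which corresponds to a balanced support. For total degree on the torus, polynomial upper bounds are known, for example for Leja points [10], but we know of no earlier lower bound beyond $\log^dn$ that holds for arbitrary nodes.

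For the special nodes $\{(z_i,z_j):i+j\le n\}$, a power law follows from Beck's solution [11] of a problem of Erdős on the products $\prod_{i<k}(z-z_i)$. Theorem 2 extends that phenomenon to nodes without product structure, by a different proof.

The closest recent work concerns Riesz bases of exponentials. Kozma, Nitzan and Olevskii [12] found a set with no such basis, and the idea of comparing translates of the spectrum is taken from there. Ortega-Cerdà [13] and Wan [14] proved that triangles and disks have none, and Huang [15] studies related questions for polynomial spaces. Such results concern two-sided $L^2$ stability, whose failure does not force large Lebesgue constants. For example, sparse grids have polylogarithmic Lebesgue constants, although their $L^2$ condition numbers grow polynomially [16]. The proofs below use no upper frame bound.

A reader interested only in the triangle needs just Sections II and IV.

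## II. Preliminaries

### A. Images and gains

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $e_u(t)=\exp(2\pi\mathrm i\,u\cdot t)$. For a finite nonempty $S\subset\mathbb Z^d$, let $\mathcal P(S)$ be the span of the tones $e_u$, $u\in S$. Its elements are the *images with support $S$*. A finite set $Y\subset\mathbb T^d$ is a *Landau-rate set* for $S$ if $|Y|=|S|$ and the samples on $Y$ determine every such image. In that case $\mathcal I$ denotes interpolation on $Y$ by $\mathcal P(S)$.

**Definition 1.** The *peak gain* $\Lambda$ of $Y$ is the least constant such that
$$\|x\|_\infty\le\Lambda\max_{y\in Y}|x(y)|,\qquad x\in\mathcal P(S).$$
The *mean-square gain* $\kappa$ is the least constant such that, for some probability weights $\mu_y$,
$$\|x\|_2^2\le\kappa^2\sum_{y\in Y}\mu_y|x(y)|^2,\qquad x\in\mathcal P(S).\tag{1}$$
For a Landau-rate set, the *aliasing gain* is $\alpha=\sup_{u\in\mathbb Z^d}\|\mathcal Ie_u\|_2$.

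For a Landau-rate set, $\Lambda$ is the Lebesgue constant. For any $Y$, sample errors bounded by one force a worst-case error of at least $\Lambda$ on every reconstruction method, linear or not. Indeed, all-zero data are consistent with both $x$ and $-x$ whenever $|x|\le1$ on $Y$.

**Fact 1.** $1\le\kappa\le\Lambda$. For a Landau-rate set, $1\le\alpha\le\kappa$.

*Proof:* Tones in $S$ give the lower bounds, and (1) applied to $\mathcal Ie_u$ gives $\alpha\le\kappa$. By the Hahn–Banach theorem, $x(t)=\sum_yc_y(t)x(y)$ with $\sum_y|c_y(t)|\le\Lambda$. Hence
$$|x(t)|^2\le\Lambda\sum_y|c_y(t)|\,|x(y)|^2.$$
Averaging over a uniform grid fine enough to compute $\|x\|_2$ exactly gives $\kappa\le\Lambda$. $\square$

**Definition 2.** A *polytope* $K\subset\mathbb R^d$ is a finite union of $d$-dimensional simplices. For a unit vector $\nu$, let $w(\nu)$ be the total area of the part of $\partial K$ with outward normal $\nu$. Then $K$ is *balanced* if $w(\nu)=w(-\nu)$ for all $\nu$.

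By Minkowski's uniqueness theorem, a convex polytope is balanced if and only if it is centrally symmetric.

Throughout, $d\ge2$. The constants $c,C>0$, and those implied by $O(\cdot)$, depend only on the polytope.

### B. The log-volume of a frequency set

Fix $Y$, probability weights $\mu_y$, and $\tau\ge0$. For $u\in\mathbb Z^d$, let $v_u=(\sqrt{\mu_y}\,e_u(y))_{y\in Y}$, which is a unit vector. For finite $\Omega\subset\mathbb Z^d$, let $V_\Omega$ be the matrix with columns $v_u$, $u\in\Omega$, and define
$$G_\Omega=V_\Omega V_\Omega^*,\qquad h(\Omega)=\log\det(\tau I+G_\Omega).$$
When $\tau=0$, only sets for which $G_\Omega$ is invertible are considered.

For subspaces $U_1,\dots,U_k$, let $\Delta(U_1,\dots,U_k)$ be the Gram determinant of the list obtained by concatenating orthonormal bases of them. For two subspaces with orthogonal projections $Q_1,Q_2$ and principal angles $\vartheta_l$,
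$$\Delta(U_1,U_2)=\prod_l(1-\cos^2\vartheta_l)\le\exp(-\operatorname{tr}Q_1Q_2).\tag{2}$$

Given $\Omega$, let
$$\Sigma=I-V_\Omega^*(\tau I+G_\Omega)^{-1}V_\Omega,$$
acting on $\ell^2(\Omega)$. If $\tau=0$, this is the orthogonal projection onto $\ker V_\Omega$. If $\tau>0$, it equals $\tau(\tau I+V_\Omega^*V_\Omega)^{-1}$. For $L\subset\Omega$, write $\Sigma_{LL}$ for the principal submatrix, and put $U(L)=\Sigma^{1/2}\ell^2(L)$.

**Fact 2.**

(a) $h(\Omega+t)=h(\Omega)$ for $t\in\mathbb Z^d$.

(b) For $u\notin\Omega$,
$$h(\Omega\cup\{u\})-h(\Omega)=\log\big(1+v_u^*(\tau I+G_\Omega)^{-1}v_u\big).$$
This increment is nonnegative, and does not increase when $\Omega$ is enlarged.

(c) $\Sigma_{LL}^{-1}=I+V_L^*(\tau I+G_{\Omega\setminus L})^{-1}V_L$, and $\log\det\Sigma_{LL}=h(\Omega\setminus L)-h(\Omega)$. In particular, $\dim U(L)=|L|$.

(d) For disjoint $L_1,\dots,L_k\subset\Omega$,
$$\log\Delta\big(U(L_1),\dots,U(L_k)\big)=h\Big(\Omega\setminus\bigcup_iL_i\Big)+(k-1)h(\Omega)-\sum_ih(\Omega\setminus L_i).$$

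*Proof:* Translating $\Omega$ conjugates $G_\Omega$ by a diagonal unitary matrix, which gives (a). Part (b) is the rank-one determinant formula, together with the fact that matrix inversion reverses order. Part (c) follows from Woodbury's identity and $\det(I-AB)=\det(I-BA)$.

For (d), note that $\Sigma_{LL}$ is the Gram matrix of the vectors $\Sigma^{1/2}\delta_u$, $u\in L$. With $L=\bigcup_iL_i$, it follows that $\Delta=\det\Sigma_{LL}/\prod_i\det\Sigma_{L_iL_i}$. Now apply (c). $\square$

## III. Balanced Polygons

Let $K$ be a polygon with vertices in $\mathbb Z^2$. In this section $\nu$ ranges over the primitive integer normals to its edges. To keep frequencies off the boundary, fix $u_0$ with $\nu\cdot u_0\notin\mathbb Z$ for all such $\nu$, and let
$$S_n=\mathbb Z^2\cap(nK+u_0).\tag{3}$$

The lines $\{z:\nu\cdot z\in\mathbb Z\}$ cut the plane into convex cells. On each cell, the *aliasing pattern* $J(z)=\{j\in\mathbb Z^2:z+j\in K\}$ is constant.

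Suppose $K$ is balanced, and cut $\partial K$ into primitive lattice segments. The integer translates of one such segment cover each parallel lattice line exactly once. So when $z$ crosses a line with normal $\nu$, the size $|J(z)|$ changes by the number of segments facing $\nu$ minus the number facing $-\nu$, up to sign. This difference is zero. Hence $|J(z)|$ is a constant $p$, and $|S_n|=pn^2$.

Only finitely many patterns occur for $z\in K$. For each of them, $\det(e_j(a_l))_{j\in J,\,l\le p}$ is a nonzero trigonometric polynomial in $a_1,\dots,a_p$. Choose these points so that none of the determinants vanishes, and sample at
$$y_{k,l}=(k+a_l)/n,\qquad k\in\{0,\dots,n-1\}^2,\quad1\le l\le p.$$

For $x=\sum_{u\in S_n}X[u]e_u$ and $z=(u-u_0)/n$, the discrete Fourier transform of the $l$th coset is
$$X_l[u]:=n^{-2}\sum_kx(y_{k,l})\,e_{-u}(y_{k,l})=\sum_{j\in J(z)}X[u+nj]\,e_j(a_l).$$
Solving this system gives $X[u]=\sum_lb_l(z)X_l[u]$ for $u\in S_n$, where $b_l$ is constant on each cell and independent of $n$. Thus the samples determine $x$, and Parseval's identity gives $\kappa=O(1)$.

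In the spatial domain,
$$x(t)=\sum_l\sum_{\mathcal C\subset K}b_l(\mathcal C)\,n^{-2}\sum_kx(y_{k,l})\,D_{\mathcal C}(t-y_{k,l}),$$
where $\mathcal C$ ranges over cells and $D_{\mathcal C}$ is the sum of the tones with frequencies in $n\mathcal C+u_0$. Since $D_{\mathcal C}$ has degree $O(n)$, Bernstein's inequality gives
$$n^{-2}\sum_k|D_{\mathcal C}(t-y_{k,l})|\le C\|D_{\mathcal C}\|_1.$$
The Dirichlet kernel of a convex polygon with $q$ sides and diameter $R\ge2$ has $L^1$ norm at most an absolute constant times $q\log^2R$ [17]. We have proved the following.

**Theorem 1.** *Balanced sampling theorem.* If $K$ is a balanced lattice polygon, then $S_n$ has a Landau-rate set consisting of $p$ cosets of $n^{-1}\mathbb Z^2$, with $\kappa=O(1)$ and $\Lambda=O(\log^2n)$.

## IV. Triangles and Simplices

Let $T_n=\{u\in\mathbb Z^d:u_i\ge0,\ \sum_iu_i\le n\}$. Thus $\mathcal P(T_n)$ consists of the polynomials of total degree at most $n$, restricted to the torus. For $2\le k\le d$, define
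$$\theta_k=\log\left[\binom{d+1}{k}\Big(\frac{k}{d+1}\Big)^k\right],\qquad
\gamma_d=\max_{2\le k\le d}\ \frac{\theta_k}{2k(k-1)\log\frac{k}{k-1}}.$$
Then $\gamma_2=\frac14\log_2\frac43$. Since $\theta_k\le\log(k^k/k!)\le k-1$, we have $\gamma_d\le\frac12$. Taking $k=\lfloor\sqrt d\rfloor$ gives $\theta_k=k-O(\log k)$ with an absolute constant, so $\gamma_d\to\frac12$.

The first lemma measures how far from orthogonal a crowded family of subspaces must be. It is a determinantal relative of the Welch bound [18].

**Lemma 1.** Let $U_0,\dots,U_d$ be $D$-dimensional subspaces of a space of dimension at most $kD+E$, where $E\ge0$. Then some $k$ of them satisfy $\log\Delta\le-\theta_kD+kE$.

*Proof:* Put $s=d+1$. We may assume that the subspaces span the space and that any $k$ of them are independent. Let the columns of $B_i$ be an orthonormal basis of $U_i$, and set
$$F=\frac1s\sum_iB_iB_i^*,\qquad\widetilde B_i=F^{-1/2}B_i.$$
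Then $\operatorname{tr}F=D$ and $\sum_i\widetilde B_i\widetilde B_i^*=sI$.

The product of the $kD$ largest eigenvalues of $F$ is at most $k^{-kD}$. So if $\widetilde B$ is the concatenation of $k$ of the $\widetilde B_i$, the corresponding subspaces satisfy
$$\Delta=\det(\widetilde B^*F\widetilde B)\le k^{-kD}\det(\widetilde B^*\widetilde B).$$

Choose the indices one at a time. When $j$ have been chosen, let $\Pi$ be the projection onto the orthogonal complement of the ranges of the chosen $\widetilde B_i$. Then
$$\sum_i\operatorname{tr}\widetilde B_i^*\Pi\widetilde B_i=s\operatorname{rank}\Pi\le s\big((k-j)D+E\big),$$
and the chosen indices contribute zero. Take next the remaining index with the smallest trace. By the arithmetic–geometric mean inequality,
$$\det(\widetilde B_i^*\Pi\widetilde B_i)\le\Big(\frac{s(k-j)}{s-j}\Big)^De^{E}.$$
The product of these $k$ determinants is $\det(\widetilde B^*\widetilde B)$. Since $\prod_{j<k}\frac{s(k-j)}{k(s-j)}=e^{-\theta_k}$, the lemma follows. $\square$

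Now let $Y$ be a Landau-rate set for $T_n$. Use equal weights and $\tau=0$, and put $\ell=\log(1+\alpha^2)$. For $t\in\mathbb Z^d$,
$$v_u^*G_{T_n+t}^{-1}v_u=\|\mathcal Ie_{u-t}\|_2^2\le\alpha^2.$$
So by Fact 2(b), adding one frequency to a set containing a translate of $T_n$ increases $h$ by at most $\ell$.

Let $\omega=n^{d-1}/(d-1)!$, and define
$$H(j)=h(T_{n+j})-h(T_n),\qquad\psi(j)=\frac{H(j)}{j\omega}.$$
Since $|T_{n+j+1}\setminus T_{n+j}|=\omega(1+O(j/n))$, for $1\le j\le Cn$ we have
$$0\le\psi(j)\le\ell\,(1+O(j/n)),\qquad|\psi(j+1)-\psi(j)|=O(\ell/j).\tag{4}$$

The next lemma shows that $\psi$ drops by a fixed amount at every scale.

**Lemma 2.** For $2\le k\le d$ and integers $1\le m\le2n$,
$$\psi((k-1)m)-\psi(km)\ge\frac{\theta_k}{k(k-1)}-O(\ell m/n).$$

*Proof:* Let $\Omega=T_{n+km}$, with barycentric coordinates $u_1,\dots,u_d$ and $u_0=n+km-\sum_{i\ge1}u_i$. For $0\le i\le d$, define the layer
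$$L_i=\{u\in\Omega:u_i<m,\ \ u_j\ge m\text{ for all }j\ne i\}.$$
The layers are disjoint and have a common size $D$. Only $O(m^2n^{d-2})$ points of $\Omega$ have two coordinates below $m$. Therefore
$$D=m\omega+O(m^2n^{d-2}),\qquad\dim\ker V_\Omega=|\Omega|-|T_n|=kD+O(m^2n^{d-2}).$$

The set $\Omega\setminus L_i$ consists of $\{u\in\Omega:u_i\ge m\}$, which is a translate of $T_{n+(k-1)m}$, and $O(m^2n^{d-2})$ further points. Removing any $k$ layers from $\Omega$ leaves a set containing a translate of $T_n$. By Fact 2(a), (b) and (d), any $k$ of the subspaces $U(L_i)$ thus satisfy
$$\log\Delta\ge(k-1)H(km)-kH((k-1)m)-O(\ell m^2n^{d-2}).$$

All $d+1$ subspaces lie in $\ker V_\Omega$. By Lemma 1, some $k$ of them satisfy
$$\log\Delta\le-\theta_km\omega+O(m^2n^{d-2}).$$
Combine the two bounds and divide by $k(k-1)m\omega$. $\square$

**Theorem 2.** *Lower bound for total degree.* For $n\ge2$, every Landau-rate set for $T_n$ satisfies
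$$\Lambda\ \ge\ \alpha\ \ge\ c\,(n/\log^2n)^{\gamma_d}.$$

*Proof:* We may assume that $n$ is large and that $\alpha\le n$, so $\ell=O(\log n)$. Let $k$ attain the maximum defining $\gamma_d$, and put $\rho=k/(k-1)$ and $m_i=\lceil\rho^i\ell\rceil$. Then $km_i=(k-1)m_{i+1}+O(1)$. Lemma 2 and (4) give
$$\psi((k-1)m_i)-\psi((k-1)m_{i+1})\ge2\gamma_d\log\rho-O\Big(\frac{\ell m_i}{n}+\frac{\ell}{m_i}\Big).$$

Sum over those $i\ge0$ for which $m_i\le n/\ell$. The error terms form geometric series with total $O(1)$, and there are $\log(n/\ell^2)/\log\rho+O(1)$ terms. By (4), the left side sums to at most $\ell+O(1)$. Hence
$$\log(1+\alpha^2)=\ell\ge2\gamma_d\log(n/\ell^2)-O(1).$$
The theorem now follows from Fact 1. $\square$

## V. Unbalanced Polytopes

In general there is no identity between layers as simple as that for the simplex. Instead, we show that imbalance forces a nonzero second difference of $h$ at every scale (Lemma 3). Each such difference is then charged to a bounded monotone quantity (Lemma 4).

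### A. Displacing the facets

Fix an unbalanced polytope $K$. Throughout Sections V-A to V-D, assume
$$\frac1n\le\varepsilon\le1,\qquad\big|S\,\triangle\,(nK\cap\mathbb Z^d)\big|\le\varepsilon n^d,\qquad|Y|\le|S|+\varepsilon n^d.\tag{5}$$
In proving a bound $\kappa\ge c\varepsilon^{-\gamma}$, we may suppose that $\varepsilon$ is small and $\kappa$ is finite. Put
$$E=\varepsilon n^d,\qquad M=\sqrt\varepsilon\,n.$$

Let $\nu_1,\dots,\nu_f$ be the distinct outward unit normals of $K$, and let $w_i=w(\nu_i)$. Triangulate $\partial(nK)$ by dilating a fixed triangulation of $\partial K$. For $u\in\mathbb Z^d$, let $s(u)$ be the signed distance to $\partial(nK)$, positive outside. Let $i(u)$ be the index of the normal of a nearest boundary simplex, with ties broken arbitrarily. For $r\in\mathbb R^f$, define
$$\Omega(r)=\{u\in\mathbb Z^d:s(u)\le r_{i(u)}\},\qquad h(r)=h(\Omega(r)).$$
Write $\nu\cdot t$ for the vector $(\nu_i\cdot t)_{i\le f}$.

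**Fact 3.** Suppose $\|r\|_\infty\le M$ and $|t|\le M$, and let $t'$ be a lattice point nearest to $t$. Then

(a) $|\Omega(r)|=|S|+n^{d-1}\sum_iw_ir_i+O(E)$;

(b) $\big|(\Omega(r)+t')\,\triangle\,\Omega(r+\nu\cdot t)\big|=O(E)$.

*Proof:* The $CM$-neighborhood of the $(d-2)$-skeleton of $\partial(nK)$ contains $O(M^2n^{d-2})=O(E)$ lattice points. If $C$ is large, then within distance $10M$ of any point outside this neighborhood, the boundary is either absent or a piece of one hyperplane. There, $\Omega(r)$ is obtained by displacing that hyperplane by $r_i$, and translation by $t$ displaces it by a further $\nu_i\cdot t$. Rounding $t$, and replacing volumes by lattice counts, introduce errors $O(n^{d-1})=O(E)$. $\square$

Define
$$\delta_i=\operatorname{sign}\big(w(\nu_i)-w(-\nu_i)\big),\qquad\beta=\sum_iw_i\delta_i,\qquad w=\sum_iw_i,\qquad\eta=\frac{\beta}{2w}.$$
Imbalance means precisely that $\beta>0$, and then $0<\eta\le\frac12$.

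For each $i\ne j$, choose $t_{ij}\in\mathbb R^d$ with
$$\nu_i\cdot t_{ij}=-\delta_i,\qquad\nu_j\cdot t_{ij}=-\delta_j.\tag{6}$$
This is possible because either the two normals are linearly independent, or $\nu_j=-\nu_i$ and $\delta_j=-\delta_i$. Put $A=2+\max|t_{ij}|$.

Use weights for which (1) holds, and set
$$b=\frac{\beta}{16(A+1)w},\qquad\tau=b\kappa^{-4},\qquad\ell=\log(1+1/\tau).$$
Thus $1\le\ell\le4\log\kappa+C$. By Fact 2(b), adding a frequency to any set increases $h$ by at most $\ell$. Facts 2(a) and 3(b) then give
$$|h(r+\nu\cdot t)-h(r)|\le C\ell E\qquad(\|r\|_\infty\le M,\ |t|\le M).\tag{7}$$

### B. Imbalance forces dependence between layers

For $0<m\le M/(10A)$, let $r$ be the vector with all coordinates $Am$. Let $r^i$ be obtained from $r$ by lowering coordinate $i$ to $(\eta-\delta_i)m$, and let $r^{ij}$ be obtained by lowering both coordinates $i$ and $j$ in this way. Define
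$$I_{ij}(m)=h(r^i)+h(r^j)-h(r)-h(r^{ij}).$$

**Lemma 3.** $\displaystyle\sum_{i\ne j}I_{ij}(m)\ge\frac\beta4\,mn^{d-1}-CE$.

*Proof:* Let $\Omega=\Omega(r)$ and $L_i=\Omega\setminus\Omega(r^i)$. These layers are disjoint. Let $Q_i$ be the orthogonal projection onto $U(L_i)$, and let $Q=\sum_iQ_i$. By Fact 3(a),
$$\operatorname{tr}Q=\sum_i|L_i|=(Aw+\beta/2)\,mn^{d-1}+O(E).\tag{8}$$

Let $P$ be the spectral projection of $\Sigma$ for the eigenvalues greater than $\tau\kappa^2$. The set $\Omega$ contains all but $O(E)$ points of $S$. So by (1), $V_\Omega^*V_\Omega$ has at least $|S|-O(E)$ eigenvalues that are at least $\kappa^{-2}$. Each gives an eigenvalue of $\Sigma$ that is at most $\tau\kappa^2$. Hence
$$\operatorname{rank}P\le Aw\,mn^{d-1}+O(E).\tag{9}$$

We next show that each $U(L_i)$ lies almost inside the range of $P$. Write $L=L_i$. The matrix
$$Z=\Sigma_{LL}^{-1/2}\big(\Sigma(I-P)\big)_{LL}\Sigma_{LL}^{-1/2}$$
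represents the compression of $I-P$ to $U(L)$ in an orthonormal basis. Thus
$$\operatorname{tr}Z=\operatorname{tr}Q_i(I-P),\qquad0\le Z\le I,\qquad Z\le\tau\kappa^2\Sigma_{LL}^{-1}.$$

With $t=-\delta_im\nu_i$, we have $\Omega\setminus L\supset\Omega(\nu\cdot t)$. By Fact 3(b), $\Omega\setminus L$ therefore contains all but $O(E)$ points of a lattice translate of $S$. Since $G_{\Omega\setminus L}$ has size $|Y|\le|S|+E$, all but $O(E)$ of its eigenvalues are at least $\kappa^{-2}$.

By Fact 2(c), on a subspace of codimension $O(E)$ the quadratic form of $\Sigma_{LL}^{-1}$ is at most that of $I+\kappa^2V_L^*V_L$. The latter matrix has trace $(1+\kappa^2)|L|$. Using $Z\le I$ on the orthogonal complement of that subspace, we obtain
$$\operatorname{tr}Q_i(I-P)\le\tau\kappa^2(1+\kappa^2)|L_i|+O(E)\le2b|L_i|+O(E).\tag{10}$$

Finally, $\operatorname{tr}(Q-P)^2\ge0$ and (10) give
$$\sum_{i\ne j}\operatorname{tr}Q_iQ_j=\operatorname{tr}Q^2-\operatorname{tr}Q\ge(1-4b)\operatorname{tr}Q-\operatorname{rank}P-O(E).$$
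By (8), (9) and the choice of $b$, this is at least $\frac\beta4mn^{d-1}-O(E)$. By (2) and Fact 2(d), $I_{ij}(m)\ge\operatorname{tr}Q_iQ_j$. $\square$

### C. Dependence can occur at only a few scales

Fix a step size $\sigma$ with $\varepsilon n\le\sigma\le M$. Let $\mathbf e_i$ be the $i$th coordinate vector of $\mathbb R^f$, and let $\mathbf 1$ be the all-ones vector. For $0\le q\le M$, define
$$W_i(q)=h\big(q(\mathbf 1-\mathbf e_i)+\sigma\mathbf e_i\big)-h\big(q(\mathbf 1-\mathbf e_i)\big).$$
This is the increment due to one sheet of thickness $\sigma$ in direction $\nu_i$, when the other facets have been displaced by $q$.

By Fact 2(b), an increment $h(r+\sigma\mathbf e_i)-h(r)$ does not increase when the other coordinates of $r$ are raised. In particular, $W_i$ is nonincreasing. By Fact 3(a),
$$0\le W_i(q)\le C\ell\sigma n^{d-1}.\tag{11}$$

Let $\rho<1$ be the maximum of $0$ and the numbers $\nu_i\cdot\nu_j$, $i\ne j$. Put $c_1=(1-\rho)\eta$ and $C_1=6A$.

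**Lemma 4.** For $\sigma\le m\le M/(10A)$ and $i\ne j$,
$$I_{ij}(m)\le\frac{Cm}{\sigma}\sum_{l=1}^f\big[W_l(c_1m)-W_l(C_1m)\big]+CR,\qquad R=\ell\Big(\sigma n^{d-1}+\frac{Em}{\sigma}\Big).$$

*Proof:* We show that $h$ is nearly affine on the box $\mathcal B=[\eta m,2Am]^f$.

Suppose $z$ has all coordinates in $[\eta m,\,2Am+\sigma]$. Apply (7) with $t=-z_l\nu_l$. The vector $z+\nu\cdot t$ has $l$th coordinate zero, and its other coordinates are at most $C_1m$. Therefore
$$h(z+\sigma\mathbf e_l)-h(z)\ge W_l(C_1m)-C\ell E.\tag{12}$$
If $z_l$ is a smallest coordinate of $z$, then the other coordinates of $z+\nu\cdot t$ are at least $(1-\rho)z_l\ge c_1m$. In that case,
$$h(z+\sigma\mathbf e_l)-h(z)\le W_l(c_1m)+C\ell E.\tag{13}$$

Define
$$g(z)=h(z)-\sum_lz_lW_l(C_1m)/\sigma.$$
If $z\le z'$ coordinatewise in $\mathcal B$, pass from $z$ toward $z'$ in steps of size $\sigma$. Use (12) for each full step, and the monotonicity of $h$ together with (11) for the remainders. This gives
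$$g(z')\ge g(z)-CR.$$

On the other hand, one can pass from $\eta m\mathbf 1$ to a point above $2Am\mathbf 1$ by raising a smallest coordinate at each step. Then (13) and (11) give
$$g(2Am\mathbf 1)-g(\eta m\mathbf 1)\le\frac{2Am}{\sigma}\sum_l\big[W_l(c_1m)-W_l(C_1m)\big]+CR.$$
Together, the last two inequalities bound the oscillation of $g$ on $\mathcal B$ by the right side of the latter, with a larger $C$.

By (6) and the choice of $A$, subtracting $\nu\cdot(mt_{ij})$ moves each of $r,r^i,r^j,r^{ij}$ into $\mathcal B$. By (7), this changes $I_{ij}(m)$ by $O(\ell E)=O(R)$. The linear part of $h$ cancels in $I_{ij}(m)$, so what remains is at most twice the oscillation of $g$. $\square$

### D. The general lower bound

**Theorem 3.** *Unbalanced sampling theorem.* Let $K\subset\mathbb R^d$ be an unbalanced polytope. There are constants $c,\gamma>0$, depending only on $K$, such that whenever (5) holds,
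$$\Lambda\ \ge\ \kappa\ \ge\ c\,\varepsilon^{-\gamma}.$$
In particular, every Landau-rate set for $nK\cap\mathbb Z^d$ has Lebesgue constant at least $cn^\gamma$.

*Proof:* Let $C_2$ be a large constant, and take $\sigma=C_2\ell\varepsilon n$. Consider scales in the range
$$C_2\ell\sigma\le m\le M/(10A).\tag{14}$$
For such $m$, both $E$ and $R$ are at most $2mn^{d-1}/C_2$. Fix $C_2$ large enough that the error terms in Lemmas 3 and 4 are absorbed by $\frac\beta8mn^{d-1}$. The two lemmas then give
$$\sum_l\big[W_l(c_1m)-W_l(C_1m)\big]\ge c\,\sigma n^{d-1}.$$

Let $m$ run through a longest geometric progression of ratio $C_1/c_1$ in (14), and let $J$ be its number of terms. The left sides telescope. By (11),
$$J\,c\,\sigma n^{d-1}\le C\ell\sigma n^{d-1},$$
so $J\le C\ell$. This also holds if (14) is empty, with $J=0$.

The ratio of the endpoints of (14) is $c\,\varepsilon^{-1/2}\ell^{-2}$. Hence
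$$\log(\varepsilon^{-1/2}\ell^{-2})\le C(J+1)\le C\ell,$$
and so $\log(1/\varepsilon)\le C\ell\le C\log\kappa+C$. Fact 1 gives the bound for $\Lambda$, and the last assertion is the case $\varepsilon=1/n$. $\square$

**Corollary 1.** *Dichotomy for polygons.* Let $K$ be a lattice polygon, and let $\Lambda_n$ be the infimum of the Lebesgue constants of Landau-rate sets for the support (3). If $K$ is balanced, then $\Lambda_n=O(\log^2n)$. Otherwise,
$$cn^\gamma\le\Lambda_n\le Cn^2.$$

*Proof:* The first statement is Theorem 1. The lower bound is Theorem 3 with $\varepsilon=C/n$. For the upper bound, choose $Y$ to maximize $|\det(e_u(y))_{u\in S_n,\,y\in Y}|$. By Cramer's rule, each Lagrange function is then bounded by one, so $\Lambda\le|S_n|$. $\square$

### E. Continuous-space images

The lower density of $Y\subset\mathbb R^d$ is the limit inferior, as $L\to\infty$, of $L^{-d}$ times the least number of points of $Y$ in a cube of side $L$.

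**Corollary 2.** Let $K$ be an unbalanced polytope. Suppose that $Y\subset\mathbb R^d$ has lower density at most $|K|+\varepsilon$, and that
$$\|x\|_\infty\le\Gamma\sup_{y\in Y}|x(y)|$$
for every bounded continuous image $x$ with spectrum in $K$. Then $\Gamma\ge c\varepsilon^{-\gamma}$.

*Proof:* We may assume that $\varepsilon$ is small. For arbitrarily large $n$, there is a cube $\mathcal Q$ of side $(1+\varepsilon)n$ containing at most $(|K|+C\varepsilon)n^d$ points of $Y$. Let $S$ consist of those $u\in\mathbb Z^d$ for which the closed ball of radius $\varepsilon$ about $u/n$ lies in $K$. Then $S$ and the set $(Y\cap\mathcal Q)/n$, reduced modulo $\mathbb Z^d$, satisfy (5) with $C\varepsilon$ in place of $\varepsilon$.

Fix a Schwartz function $\phi$ with spectrum in the unit ball and $|\phi|\le\phi(0)=1$. Let $x\in\mathcal P(S)$ have $\|x\|_\infty=1$. By periodicity, $|x(t_0/n)|=1$ at some $t_0$ in the cube of side $n$ concentric with $\mathcal Q$.

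The image $x(t/n)\phi(\varepsilon(t-t_0))$ has spectrum in $K$ and supremum norm one. When $n$ is large, its modulus outside $\mathcal Q$ is at most $1/(2\Gamma)$. It follows that
$$\max_{y\in Y\cap\mathcal Q}|x(y/n)|\ge1/\Gamma.$$
So the peak gain of the reduced set is at most $\Gamma$, and Theorem 3 applies. $\square$

## VI. Concluding Remarks

This paper has shown that the logarithmic error growth of Manhattan sampling depends on the balance of its spectral support. Without balance, every sampling set at or near the Landau rate amplifies bounded errors polynomially, even though the ideal lowpass filter does not. For lattice polygons, balance is also sufficient for logarithmic growth.

Several questions remain. First, the best exponent for the triangle is not determined here. Second, the method says nothing about balanced polytopes in dimension three and higher. In particular, it does not treat the octahedron, and so it does not decide whether the real cube has an analogue of the Padua points. The asymmetry there lies along edges rather than facets. Finally, one could seek an analogue of Lemma 4 for curved boundaries, where a translation no longer displaces a whole facet by a constant amount.
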